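\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\title[Cohomology support loci in large rank]
{Cohomology support loci in large rank:\\ the curves behind Hitchin's map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

In rank one, families of local systems with nonzero first cohomology have a single source. This was shown by Beauville \cite{be}, following Green and Lazarsfeld \cite{gl}.

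\begin{thm}\label{thm:beauville}
Let $X$ be a smooth complex projective variety. There are finitely many pencils $f_i:X\to C_i$ such that each positive dimensional component of
$$\{\chi\in H^1(X,\C^*)\mid H^1(X,\C_\chi)\neq 0\}$$
is a translate of one of the groups $f_i^*H^1(C_i,\C^*)$.
\end{thm}

We look for a statement of this kind which holds in all ranks at once. Let $M_{Dol}(X,n)$ be Simpson's moduli space of polystable Higgs bundles $(E,\theta)$ of rank $n$ with vanishing rational Chern classes. It is homeomorphic to the character variety $M_B(X,n)$. Hitchin's map $h$, which records the characteristic polynomial of $\theta$, is proper \cite{s}. Let $\Sigma^k_m(X,n)\subseteq M_{Dol}(X,n)$ be the locus where $\dim H^k(E,\theta)\ge m$. For $m=0$ this is the whole moduli space. Our starting point is a theorem of Arapura \cite{a}.

\begin{thm}\label{thm:arapura}
The set $\Sigma^k_m(X,n)$ is Zariski closed and invariant under scaling of $\theta$. On the normalization of a component containing a stable point, the connected components of the general fibers of $h$ are abelian varieties of half the total dimension.
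\end{thm}

This takes the place of the assertion that the components in \ref{thm:beauville} are tori. It leaves open the other two assertions, that the components come from curves and that finitely many curves suffice. In rank two these are understood through the work of Corlette and Simpson \cite{cs} and of Tran \cite{t}. Zuo's factorization theorem \cite{z} gives information when the rank is small compared with $\dim X$. We treat the opposite range, where $X$ is fixed and $n$ is arbitrary. The dimension of a component is then at most a constant times $n^2$, and curves attain this order of growth. (See \cite{r} for the growth problem for general groups.) We will show that curves account for the base of every one of the integrable systems in \ref{thm:arapura}, up to an error which is linear in $n$.

To say this, we allow pencils to be multivalued. A \emph{web} $W$ on $X$ is a family of divisors, generically irreducible and distinct, parameterized by a smooth projective curve $C$. If $a$ of the divisors pass through a general point, we get an $a$-valued map $f$ from $X$ to $C$. An $r$-valued meromorphic one-form $\mu$ on $C$ pulls back to an $ar$-valued meromorphic one-form on $X$. If some $f^*\mu\ne0$ has no poles, then there is a $\Q$-divisor $N=K_C+\Delta$ such that, for every $\mu$, the form $f^*\mu$ has no poles exactly when the characteristic polynomial of $\mu$ lies in
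$$\cA_r(W)=\bigoplus_{j=1}^r H^0(C,\lfloor jN\rfloor).$$
This is the Hitchin base of the pair $(C,\Delta)$. We call $W$ \emph{hyperbolic} if $\deg N>0$, and we define its \emph{weight} to be the rational number $\deg N/a^2$. A pencil of genus $g\ge 2$ with reduced fibers has weight $2g-2$. Precise definitions are in section 4. In section 5 we prove the main result:

\begin{thm}\label{thm:main}
Let $X$ be a smooth complex projective variety. There is a constant $\gamma$, depending only on $X$, for which the following hold.
\begin{enumerate}
\item For each $\epsilon>0$, there are only finitely many hyperbolic webs of weight at least $\epsilon$ on $X$.
\item Let $\Sigma$ be an irreducible component of $\Sigma^k_m(X,n)$, for any $k,m,n$. There are hyperbolic webs $W_1,\dots,W_s$, with $s\ge0$, and integers $r_i$ with $\sum a_ir_i\le n$, such that the image of the pullback map
$$\cA_{r_1}(W_1)\times\dots\times\cA_{r_s}(W_s)\longrightarrow \bigoplus_{j=1}^nH^0(X,S^j\Omega^1_X)$$
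contains a subvariety of $h(\Sigma)$ of codimension at most $11\gamma n$. (The remaining $n-\sum a_ir_i$ eigenforms are zero.) The preimage of this subvariety has codimension at most $11\gamma n$ in $\Sigma$.
\item If only the finitely many webs of (1) are allowed in (2), then the same holds with codimension at most $\frac12\epsilon n^2+13\gamma n$.
\end{enumerate}
\end{thm}

The constant is explicit. The linear error cannot be improved, even for components with a stable point (example \ref{ex:product}).

The method also gives the size of the natural target of $h$. This is the spectral base $\cB_n$ of Chen and Ng\^o \cite{cn}, the space of all $n$-valued one-forms on $X$ without poles.

\begin{thm}\label{thm:dim}
Let $\delta\in\Q$ be the largest weight of a hyperbolic web on $X$, or $0$ if there is none. Then
$$\dim\cB_n=\tfrac12\delta n^2+O(n)\qquad\text{and}\qquad \dim M_B(X,n)\le \delta n^2+26\gamma n .$$
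\end{thm}

These results fall short of a full analogue of \ref{thm:beauville} in two ways. They describe the eigenforms of the Higgs fields, and we do not prove that the local systems themselves are transforms of local systems on the curves $C_i$. They also say nothing about components whose dimension is below the linear threshold.

The proof concerns spectral varieties, which are compact lagrangian subvarieties of $T^*X$. As in the work of Donagi and Markman \cite{dm}, a first order deformation of one of them is a holomorphic one-form on it. The zeros of this form are the points where the variety meets its neighbour, so B\'ezout's theorem bounds their number by $O(n^2)$. On the other hand, a space of $q$ one-forms produces on the order of $q^2$ zeros, unless most of the forms come from a pencil. So when $q$ is much larger than $n$, the spectral variety carries a pencil. We then show that most of its deformations stay inside a fixed algebraic variety of dimension $\dim X+1$. Scaling degenerates this variety to a cone, whose components give the webs. Finiteness comes from the rigidity of hyperbolic webs.

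Examples are collected in the last section. Varieties are irreducible, schemes are treated as sets of complex points, and $d=\dim X$. We assume $d\ge2$, since both theorems are clear for curves.

\section{Wedge products of one-forms}

Let $S$ be a smooth projective variety and let $U\subseteq H^0(S,\Omega^1_S)$ be a subspace of dimension $q$. Write $\rho(U)$ for the rank of $\wedge^2U\to H^0(S,\Omega^2_S)$. A subspace $U'\subseteq U$ is \emph{isotropic} if $\rho(U')=0$. Write $\beta(U)$ for the largest dimension of an isotropic subspace.

Two nonzero forms have zero wedge product exactly when they are proportional over $\C(S)$. So distinct maximal isotropic subspaces meet in $0$. By the theorem of Castelnuovo and de Franchis, a maximal isotropic subspace of dimension at least $2$ equals $U\cap f^*H^0(\Gamma,\Omega^1_\Gamma)$, for a morphism $f:S\to\Gamma$ with connected fibers onto a curve of genus at least $2$.

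The classical lower bounds for $\rho(U)$ are linear in $q$; see \cite{lp,mp}. We need a quadratic one. The normalization used in the proof is modelled on the balanced metrics of geometric invariant theory.

\begin{prop}\label{prop:cdf}
If $S$ is a surface, then $4\rho(U)\ge q\,(q-\beta(U))$.
\end{prop}

\begin{proof}
Write $\rho=\rho(U)$ and $\beta=\beta(U)$. Suppose first that $2\beta\ge q$. It is enough to show that $\rho\ge\beta(q-\beta)$. This is clear if $\beta\le 1$, since then $q\le2$. Otherwise let $U'$ be isotropic of dimension $\beta$, let $f$ be its pencil, and let $\beta_1,\dots,\beta_{q-\beta}$ be a basis of a complement. A holomorphic one-form which vanishes on one smooth fiber of $f$ has zero periods on all smooth fibers, so it vanishes on all of them. If it lies in $U$, then it lies in $U'$ by maximality. Hence the $\beta_j$ are independent on every smooth fiber. Suppose that $\sum\alpha_j\wedge\beta_j=0$ with $\alpha_j\in U'$. Fix $\alpha_0\ne0$ in $U'$ and write $\alpha_j=\phi_j\alpha_0$ with $\phi_j\in\C(\Gamma)$. Then $\sum\phi_j\beta_j$ vanishes on a general fiber, so all $\phi_j$ are zero. This proves the first case.

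Now suppose that $2\beta<q$. We will show that $4\rho\ge q^2$. For a holomorphic two-form put $\|\sigma\|^2=\int_S\sigma\wedge\bar\sigma$. Fix a hermitian metric on $U$. To a positive hermitian operator $P$, with eigenvalues $p_1\ge\dots\ge p_q$ and orthonormal eigenvectors $\alpha_j$, attach the closed semipositive form
$$\eta_P=\sqrt{-1}\sum p_j\,\alpha_j\wedge\bar\alpha_j .$$
We have
$$\int_S\eta_P^2=2\sum_{j<k}p_jp_k\|\alpha_j\wedge\alpha_k\|^2\ \ge\ 2p_1p_{\beta+1}\sum_{k=2}^{\beta+1}\|\alpha_1\wedge\alpha_k\|^2 .$$
The last sum is never zero, by the definition of $\beta$. It has a positive lower bound because the unitary group is compact. If $\det P=1$, then $1\le p_1^\beta p_{\beta+1}^{q-\beta}$, and so $p_1p_{\beta+1}\ge p_1^{1-\beta/(q-\beta)}$. The exponent is positive. Therefore $\int\eta_P^2$ attains a positive minimum on $\{\det P=1\}$.

Absorb the $p_j$ of a minimizer into the basis, and put $\eta=\sqrt{-1}\sum\alpha_j\wedge\bar\alpha_j$. The first variation vanishes, so the matrix $\int\sqrt{-1}\,\alpha_j\wedge\bar\alpha_k\wedge\eta$ is scalar. After scaling the basis, we may assume that it is the identity. Then $\int\eta^2=q$.

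Give $U$ the metric for which this basis is orthonormal. For a unit vector $\alpha$, the class $e_\alpha=[\sqrt{-1}\,\alpha\wedge\bar\alpha]$ satisfies $e_\alpha^2=0$ and $e_\alpha\cdot\eta=1$. The Hodge index theorem, applied to $e_\alpha+e_{\alpha'}$ and $\eta$, gives
$$\|\alpha\wedge\alpha'\|^2=e_\alpha\cdot e_{\alpha'}\le 2/q$$
for all unit vectors $\alpha,\alpha'$.

Let $\sigma_1,\dots,\sigma_\rho$ be an orthonormal basis of the image of $\wedge^2U$, and let $\mu=\sum\sigma_j\wedge\bar\sigma_j$. By the Cauchy--Schwarz inequality, $\sigma\wedge\bar\sigma\le\|\sigma\|^2\mu$ pointwise for every $\sigma$ in this image. Given $x\in S$, change the basis of $U$ unitarily so that $\alpha_3,\dots,\alpha_q$ vanish at $x$. This does not change $\eta$. With $\sigma=\alpha_1\wedge\alpha_2$ we get, at $x$,
$$\eta^2=2\,\sigma\wedge\bar\sigma\le\frac4q\,\mu .$$
Integrating over $S$ gives $q\le 4\rho/q$.
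\end{proof}

In the other direction, $\rho(U)$ is controlled by the number of zeros of a form in $U$. The argument is the one behind Bogomolov's inequality $c_1^2\le4c_2$.

\begin{lemma}\label{lemma:zeros}
Let $S$ be a surface with a generically finite morphism to a projective space. Let $g$ be the genus of the preimage of a general hyperplane. If $\rho(U)>0$, then there is an integer $z\ge0$ with
$$\rho(U)\le 4z+4g$$
and with the following property. For every dense Zariski open set $O\subseteq S$, a general element of $U$ has at least $z$ nondegenerate zeros in $O$.
\end{lemma}

\begin{proof}
The space $U$ generates $\Omega^1_S$ at a general point. After blowing up, we may assume that the resulting rational map to a Grassmannian is a morphism. The evaluation map then factors as
$$U\otimes\cO_S\twoheadrightarrow\cG\hookrightarrow\Omega^1_S$$
with $\cG$ locally free of rank two. Put $z=c_2(\cG)$ and $D=c_1(\cG)$. Since $U$ generates $\cG$, a general element of $U$ has exactly $z$ zeros as a section of $\cG$. They are nondegenerate and avoid any given proper closed subset. So $z$ has the stated property.

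We use two theorems of Bogomolov \cite{bo}. If $D^2>4z$, then $\cG$ has an invertible subsheaf $A$ with $2A-D$ big. And no invertible subsheaf of $\Omega^1_S$ is big. As $D$ is nef, it follows that $D^2\le 4z$.

Let $H$ be the pullback of a hyperplane. The system $|D+H|$ is free, and it maps $S$ onto a nondegenerate surface of degree at most $(D+H)^2$. Since $K_S-D$ is effective, $D\cdot H\le K_S\cdot H=2g-2-H^2$. Therefore
$$\rho(U)\le h^0(D)\le h^0(D+H)\le (D+H)^2+2\le 4z+4g .\qedhere$$
\end{proof}

\section{Families of spectral varieties}

Fix a very ample divisor $H$ on $X$, with $\cO(1)=\cO(H)$. We use the same letter for its pullbacks. Choose $l\ge1$ so that $T_X(l)$ and $\Omega^1_X\otimes K_X^{-1}(l-d+2)$ are globally generated, and put
$$\gamma=l\,H^d .$$
If $X'\subseteq X$ is a smooth surface cut out by $d-2$ members of $|H|$, then $T_{X'}(l)=\Omega^1_{X'}\otimes K_{X'}^{-1}(l)$ is globally generated too. The sections of $\cO(l)$ and $T_X(l)$ embed $T^*X$ in a projective space, with hyperplane class $lH$. Let $\lambda$ be the tautological one-form on $T^*X$.

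We regard a point of $\bigoplus_{j=1}^nH^0(X,S^j\Omega^1_X)$ as a monic polynomial of degree $n$ in a variable $y$. Let $\cB_n$ be the set of polynomials which, at every $x\in X$, factor as $\prod(y-\lambda_j)$ with $\lambda_j\in T^*_xX$. The elementary symmetric functions give a finite injective map on the $n$th symmetric product of $T^*_xX$. Hence $\cB_n$ is Zariski closed, and the unordered roots depend continuously on the polynomial and on $x$. Scaling the roots gives an action of $\C^*$ with positive weights. Invariant subsets will be called \emph{conic}. The components of a Higgs field commute, so $h$ takes values in $\cB_n$.

A \emph{spectral variety} of degree $n$ is a closed subvariety $L\subset T^*X$ which is finite and surjective of degree $n$ over $X$. For $b\in\cB_n$, the roots of $b$ form a closed set $|b|\subset T^*X$. It is finite over $X$, and by continuity of the roots all of its components are spectral varieties. Conversely, the symmetric functions of the sheets of a spectral variety are bounded, so they extend over $X$. Thus $\cB_n$ is the set of effective sums of spectral varieties of total degree $n$. The local sheets of a spectral variety are \emph{closed} one-forms, because $\lambda$ becomes a holomorphic form on a projective resolution. For a Zariski closed set $Y\subseteq T^*X$, the condition $|b|\subseteq Y$ is constructible and stable under limits, so it is Zariski closed.

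For a partition $n=n_1+\dots+n_s$, multiplication of polynomials is a finite equivariant map $\prod\cB_{n_i}\to\cB_n$. The spectral varieties of degree $n$ form the complement of the images of these maps with $s\ge2$, so they form an open subset of $\cB_n$. Call a closed subvariety of $\cB_n$ \emph{integral} if it meets this open set.

Every point of $\cB_n$ is a sum of spectral varieties. So for any closed subvariety $B\subseteq\cB_n$, there is a partition, and a component
\begin{equation}\label{eq:split}
\hat B\subseteq B_1\times\dots\times B_s\subseteq\cB_{n_1}\times\dots\times\cB_{n_s}
\end{equation}
of the preimage of $B$, such that $\hat B\to B$ is finite and surjective, and the closure $B_i$ of each projection of $\hat B$ is integral. If $B$ is conic, then so are $\hat B$ and the $B_i$.

For the rest of this section, $B\subseteq\cB_n$ is integral of dimension $q$. Resolve the universal spectral variety and shrink the base. We obtain a smooth dense open set $B^\circ\subseteq B$, a smooth projective morphism $\cS\to B^\circ$, and a map $e:\cS\to T^*X$, such that each fiber $S_t$ is a resolution of the spectral variety $L_t$. We can assume that the resolution changes nothing over the part of $B^\circ\times X$ where the $n$ roots are distinct. There $\cS$ is \'etale over $B^\circ\times X$, and $e$ is given locally by a sheet $\lambda(x,t)$.

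The holomorphic two-form $e^*d\lambda$ vanishes on every fiber. Given $v\in T_tB$, contract this form with local lifts of $v$ and restrict to $S_t$. The result does not depend on the lifts, so it is a global form
$$\kappa(v)\in H^0(S_t,\Omega^1_{S_t}).$$

\begin{lemma}\label{lemma:ks}
On the \'etale locus $\kappa(v)=\partial_v\lambda(x,t)$. The map $\kappa$ is injective. For the Gauss--Manin connection, $\nabla_v[\lambda]=[\kappa(v)]$ in $H^1(S_t,\C)$.
\end{lemma}

\begin{proof}
For the first statement, lift $v$ keeping $x$ fixed. If $\kappa(v)=0$, then $v$ kills the symmetric functions of the sheets, and these are the coordinates on $B$. The last statement is Cartan's formula for the Lie derivative.
\end{proof}

Put $U_t=\kappa(T_tB)$.

\begin{prop}\label{prop:bezout}
For $t\in B^\circ$ we have $q\,(q-\beta(U_t))\le 25\gamma^2n^2$.
\end{prop}

\begin{proof}
Let $X'\subseteq X$ be a general surface cut out by members of $|H|$. Its preimage $S'\subseteq S_t$ is a smooth connected surface, birational to its image in $T^*X$. Let $\omega$ be the pullback of the Fubini--Study form of $H$. For a nonzero holomorphic $j$-form $\sigma$ on $S_t$, with $j\le2$,
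$$\int_{S'}\sigma\wedge\bar\sigma\wedge\omega^{2-j}=\int_{S_t}\sigma\wedge\bar\sigma\wedge\omega^{d-j}\ne0 .$$
So restriction to $S'$ does not change $q$, $\rho$ or $\beta$. We may assume that $\rho>0$. Let $z$ and $g$ be given by \ref{lemma:zeros}, applied to $S'\to X'$. A general member of $|H|$ on $S'$ is birational to a projective curve of degree $\gamma n$, so $g\le\frac12\gamma^2n^2$. We will show that $z\le\gamma^2n^2$. Then \ref{prop:cdf} and \ref{lemma:zeros} give $q(q-\beta)\le16z+16g\le24\gamma^2n^2$.

Choose $v$ such that $\kappa(v)|_{S'}$ has $z$ nondegenerate zeros in the \'etale locus, and choose an arc $t(\tau)$ through $t$ with tangent vector $v$. Near each of these zeros,
$$\frac{\lambda(x,t(\tau))-\lambda(x,t)}{\tau}\Big|_{X'}\longrightarrow\kappa(v)|_{S'}\qquad(\tau\to0).$$
So for small $\tau\ne0$, the left side has a nondegenerate zero near each of them.

Form the fiber product of $S'$ and $L_{t(\tau)}$ over the open subset of $X'$ where both have $n$ distinct sheets. Let $F$ be a smooth compactification on which both maps to $T^*X$ are regular. It is a possibly disconnected surface of degree $n^2$ over $X'$. The difference of the two maps gives a section of the pullback of $\Omega^1_{X'}$, and we have just found $z$ isolated zeros of it. Pairing with $H^0(X',T_{X'}(l))$, we see that these are isolated base points of a linear subsystem of $|lH|$ on $F$.

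Discard the components of $F$ on which the section is identically zero, and let $M$ be the moving part of the system on the others. Both $M$ and $H$ are nef, so
$$z\le M^2\le (lH)^2\cdot F\le l^2H^dn^2\le\gamma^2n^2 .\qedhere$$
\end{proof}

\begin{thm}\label{thm:sweep}
Let $t$ be a general point of an integral subvariety $B\subseteq\cB_n$. There is a germ of a complex submanifold $B'\subseteq B$ through $t$, of codimension at most $10\gamma n$, and an algebraic subvariety $Y\subseteq T^*X$ of dimension at most $d+1$, such that $L_{t'}\subseteq Y$ for all $t'\in B'$.
\end{thm}

\begin{proof}
If $q\le10\gamma n$, take $B'=\{t\}$ and $Y=L_t$. So let $q>10\gamma n$. Shrink $B^\circ$ so that $\beta=\beta(U_t)$ is constant. By \ref{prop:bezout}, $q-\beta$ is less than both $q/4$ and $10\gamma n$. In particular $\beta\ge2$, and $U_t$ has a unique isotropic subspace $U'_t$ of dimension $\beta$.

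By uniqueness, this subspace and its pencil are defined over the function field of $B$. After shrinking again, the pencils $f_t:S_t\to\Gamma_t$ form a family over $B^\circ$, with the $\Gamma_t$ varying smoothly. So the groups $f_t^*H^1(\Gamma_t,\C)$ form a local subsystem. Trivialize the local systems near $t$, and consider the holomorphic map
$$t'\longmapsto[\lambda|_{S_{t'}}]\in H^1(S_t,\C)/f_t^*H^1(\Gamma_t,\C).$$
A holomorphic one-form whose class comes from $\Gamma_{t'}$ is the pullback of a holomorphic form. So by \ref{lemma:ks}, the kernel of the differential at $t'$ is $\kappa^{-1}(U'_{t'})$. The rank is therefore constant. Let $B'$ be the germ at $t$ of the level set. It is a manifold of dimension $\beta$, and $\kappa(T_{t'}B')=U'_{t'}$ at each of its points.

Let $\cS'$ be the part of $\cS$ over $B'$. The forms in $U'_{t'}$ are pointwise proportional, so $e|_{\cS'}$ has rank at most $d+1$ on the \'etale locus. Let $Y$ be the Zariski closure of $e(\cS')$. It remains to bound its Hilbert function. We do this by Siegel's method of counting orders of vanishing.

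Fix independent vectors $v_0,v_1\in T_tB'$. For $v\in T_tB'$ put $\phi_v=\kappa(v)/\kappa(v_0)$, a rational function on $S_t$. Let $G$ be a homogeneous polynomial of degree $m$ which does not vanish on $Y$. Then $e^*G$ vanishes to some finite order $j$ along $S_t\subset\cS'$. Its leading term is a nonzero homogeneous polynomial map of degree $j$,
$$G_j:T_tB'\longrightarrow H^0(S_t,\cO(mlH)).$$

Near a general point of $S_t$, the map $e|_{\cS'}$ is a submersion onto a smooth analytic germ of dimension $d+1$. In this germ $L_t$ is a smooth hypersurface, say $\{u=0\}$. By \ref{lemma:ks}, the derivative of $e^*u$ in the direction $v$ is $\phi_v$ times its derivative in the direction $v_0$, and the latter is nonzero. On the germ, $G$ is a power of $u$ times a function which does not vanish identically on $L_t$. It follows that
$$G_j(v)=\phi_v^{\,j}\,G_j(v_0).$$

This has two consequences. First, $G_j(v_0)\neq0$, and it determines $G_j$. Second, $G_j(v_1)$ is regular, so the divisor of $G_j(v_0)$ contains $j$ times the polar divisor of $\phi_{v_1}$. As $\phi_{v_1}$ is nonconstant, its polar divisor has positive intersection with $H^{d-1}$. Therefore $j\le m\gamma n$.

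Filter the polynomials of degree $m$ on $Y$ by their order of vanishing along $S_t$. We find that they form a space of dimension at most
$$(m\gamma n+1)\,h^0(S_t,\cO(mlH))=O(m^{d+1}).$$
Hence $\dim Y\le d+1$.
\end{proof}

\section{Webs}

By a \emph{cone} we mean a closed conic subvariety $Y\subset T^*X$ of dimension $d+1$ whose projectivization $\PP(Y)$ dominates $X$. Let $Z$ be a resolution of $\PP(Y)$. The projection $p:Z\to X$ is generically finite, and we write $a$ for its degree. Let $\cT\subset p^*\Omega^1_X$ be the tautological line subbundle. Its total space maps properly and birationally onto $Y$. Put
$$\cA_r(Y)=\bigoplus_{j=1}^rH^0(Z,\cT^{j}).$$
An element of $\cA_r(Y)$ is a monic polynomial whose roots lie in $\cT$. Collecting the roots at the $a$ points over a general point of $X$ gives a bounded $ar$-valued one-form. This defines an equivariant morphism
$$\nu:\cA_r(Y)\longrightarrow\cB_{ar}.$$

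\begin{lemma}\label{lemma:nu}
The map $\nu$ is finite. Every $b\in\cB_n$ with $|b|\subseteq Y$ is the sum of a multiple of the zero section and an element of $\nu(\cA_r(Y))$, for some $r\ge0$.
\end{lemma}

\begin{proof}
The weights are positive and $\nu^{-1}(0)=\{0\}$, so $\nu$ is finite. Let $L\subset Y$ be a spectral variety other than the zero section. It dominates $X$, so it has a strict transform in the total space of $\cT$. This is a compact hypersurface, finite over $Z$. Hence it is defined by a monic polynomial with coefficients in the spaces $H^0(Z,\cT^j)$. Multiply these polynomials over the components of $b$.
\end{proof}

A cone $Y$ is a \emph{web} if, for a suitable $Z$, there is a morphism $f:Z\to C$ with connected fibers onto a smooth curve, such that $\cT$ and $f^*K_C$ have the same image in $\Omega^1_Z$ at the generic point. The field $\C(C)$ consists of the functions whose differentials lie in $\cT$, so $C$ is determined by $Y$. A general fiber of $f$ is birational to the projectivized conormal variety of a prime divisor $D_c\subset X$. Thus $Y$ is the closure of the union of the conormal varieties of the $D_c$, which agrees with the description in the introduction. Put $e_Y=D_c\cdot H^{d-1}$.

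For a web we can write $\cT=f^*K_C\otimes\cO(E)$ for a well defined divisor $E$. Suppose that the components of $E$ which dominate $C$ have nonnegative coefficients. Then there is a largest $\Q$-divisor $\Delta$ on $C$ with $f^*\Delta\le E$, and we put $N=K_C+\Delta$. This does not depend on the choice of $Z$. The web is \emph{hyperbolic} if $N$ is defined and $\deg N>0$. Its \emph{weight} is $w(Y)=\deg N/a^2$.

The next lemma adapts Bogomolov's analysis of invertible subsheaves of $\Omega^1$; compare \cite{bo,c1}.

\begin{lemma}\label{lemma:web}
Let $Y$ be a cone.
\begin{enumerate}
\item Suppose that $Y$ is a web. If some $H^0(Z,\cT^j)$ with $j>0$ is nonzero, then $N$ is defined. Whenever $N$ is defined, $H^0(Z,\cT^j)=H^0(C,\lfloor jN\rfloor)$ for all $j>0$.
\item If $Y$ contains two spectral varieties, neither of which is a scalar multiple of the other, then $Y$ is a hyperbolic web.
\end{enumerate}
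\end{lemma}

\begin{proof}
If $\sigma\in H^0(Z,\cT^j)$, then the local branches of $\sigma^{1/j}$ are sheets of $\nu(y^j-\sigma)$. So they are closed one-forms.

In case (1), write $\sigma=u\,(f^*\alpha)^j$, with $\alpha$ a nonzero rational one-form on $C$ and $u\in\C(Z)$. Closedness says that $u$ is constant on the fibers. So $\sigma=f^*\sigma_0$ for a rational $j$-differential $\sigma_0$ on $C$. A nonzero section of this form is regular exactly when $f^*\mathrm{div}(\sigma_0)+jE\ge0$. This holds exactly when $\Delta$ is defined and $\mathrm{div}(\sigma_0)+j\Delta\ge0$.

In case (2), some $H^0(Z,\cT^m)$ with $m>0$ contains a section $\sigma\ne0$, by \ref{lemma:nu}. Suppose that $h^0(\cT^j)\le1$ for all $j$. Then any section $\sigma_j$ of $\cT^j$ has $\sigma_j^m$ proportional to $\sigma^j$. So the roots of every element of $\cA_r(Y)$ are locally constant multiples of $\sigma^{1/m}$. By \ref{lemma:nu}, this contradicts the hypothesis.

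Hence some $\cT^j$ has independent sections $\sigma,\sigma'$. Both have closed $j$th roots, so the differential of $\sigma'/\sigma$ lies generically in $\cT$. Resolving this function and taking its Stein factorization shows that $Y$ is a web. By (1), $h^0(\lfloor jN\rfloor)\ge2$, so $\deg N>0$.
\end{proof}

\begin{lemma}\label{lemma:numerics}
For a hyperbolic web $Y$ we have $e_Y\deg N\le\gamma a$. Consequently
$$w(Y)\le\frac{\gamma}{a\,e_Y}\qquad\text{and}\qquad\dim\cA_r(Y)\le\tfrac12w(Y)(ar)^2+2\gamma ar .$$
For fixed $Y$, $\dim\cA_r(Y)=\frac12w(Y)(ar)^2+O(r)$.
\end{lemma}

\begin{proof}
The bundle $\cT^{-1}(l)$ is a quotient of $p^*T_X(l)$, so it is nef. Also $\cT-f^*N$ is represented by the effective $\Q$-divisor $E-f^*\Delta$. Intersecting with $H^{d-1}$ gives
$$e_Y\deg N\le\cT\cdot H^{d-1}\le\gamma a.$$
Since $h^0(\lfloor jN\rfloor)\le j\deg N+1$, we get $\dim\cA_r(Y)\le\frac12r(r+1)\deg N+r$, and this gives the upper bound. The last statement follows from the Riemann--Roch theorem.
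\end{proof}

For pencils, the next theorem is a form of the finiteness theorem of de Franchis and Severi; compare \cite{c1,cs}.

\begin{thm}\label{thm:finite}
For each $\epsilon>0$, there are only finitely many hyperbolic webs of weight at least $\epsilon$.
\end{thm}

\begin{proof}
By \ref{lemma:numerics}, we may fix $a$ and $e_Y$. We first show that the webs in question form a bounded family. The class $A=(l+1)H-\cT$ is pulled back from a fixed very ample class on $\PP(T^*X)$. Both $A$ and $H$ are nef on $Z$, and $\cT$ is $\Q$-effective because $\deg N>0$. So
$$\deg\PP(Y)=A^d\le(l+1)^d\,a\,H^d ,$$
and the $\PP(Y)$ lie in finitely many Chow varieties.

A cone is a web with the given value of $e_Y$ exactly when a dense subset of $\PP(Y)$ is covered by projectivized conormal varieties of prime divisors of degree $e_Y$. For the converse direction, note that these are integral hypersurfaces of the hyperplane field defined by $\cT$. So only one passes through a general point, and they are the fibers of a rational map to a curve. The divisors of degree $e_Y$ form a bounded family, so this condition on $Y$ is constructible.

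Suppose that there are infinitely many hyperbolic webs with the given invariants. Then there is a variety $P$ of positive dimension which parameterizes distinct webs $Y_t$, among which the hyperbolic ones are dense. Construct $Z$, $f$, $C$ and $E$ for the geometric generic member, and spread them out over an \'etale cover of an open subset of $P$. We still call the base $P$. After shrinking it, the components and multiplicities of $E$, and of the fibers of $f$ containing components of $E$, are preserved by specialization.

Since some member is hyperbolic, so is the geometric generic member. It therefore contains a spectral variety other than the zero section. Spreading this out as well, we obtain smooth projective families $\cS\to P$ and $\mathcal C\to P$, with maps
$$e:\cS\to T^*X,\qquad \phi:\cS\to\mathcal C .$$
Here $S_t$ resolves a nonzero spectral variety in $Y_t$, and $\phi$ is induced by $f_t:Z_t\to C_t$.

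The holomorphic one-form $e^*\lambda$ on $\cS$ vanishes on the general fibers of $\phi$. Along a connected component of such a fiber, it is a section of the conormal bundle. That bundle is trivial and the fiber is compact, so the section is constant. Hence, near a general point of $\cS$, the form $e^*\lambda$ is pulled back from $\mathcal C$, and so is $e^*d\lambda$.

Contract $e^*d\lambda$ with a lift of $v\in T_tP$ and restrict to $S_t$. As in \ref{lemma:ks}, the result is $\partial_v\lambda(x,t)$. So both $\partial_v\lambda(x,t)$ and $\lambda(x,t)$ are pulled back from the curve $C_t$, and they are proportional. The line spanned by $\lambda(x,t)$ in $T^*_xX$ is thus locally independent of $t$. These lines fill out an open subset of $Y_t$. So $Y_t$ is locally constant, which is a contradiction.
\end{proof}

\section{Cohomology support loci}

Suppose that we are given hyperbolic webs $Y_1,\dots,Y_s$ and integers $r_i$ with $\sum a_ir_i\le n$. Adding the maps $\nu$, together with $n-\sum a_ir_i$ copies of the zero section, gives a finite equivariant map
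\begin{equation}\label{eq:pullback}
\cA_{r_1}(Y_1)\times\dots\times\cA_{r_s}(Y_s)\longrightarrow\cB_n .
\end{equation}
By \ref{lemma:web}, this is the pullback map of the introduction.

\begin{thm}\label{thm:conic}
Every closed conic subvariety $B\subseteq\cB_n$ contains a closed conic subvariety $B_0$ of codimension at most $11\gamma n$ which lies in the image of one of the maps \eqref{eq:pullback}.
\end{thm}

\begin{proof}
Decompose $B$ as in \eqref{eq:split}. Take a general point of $\hat B$, so that the projections to the $B_i$ are submersions there. Apply \ref{thm:sweep} to each $B_i$, and intersect the preimages of the resulting germs. The intersection has codimension at most $\sum10\gamma n_i=10\gamma n$. Hence there is a Zariski closed set $Y\subset T^*X$ of dimension at most $d+1$ such that $\{b\in B: |b|\subseteq Y\}$ has a component $B'$ of codimension at most $10\gamma n$.

Next we pass to asymptotic cones. The closure of $\{(\tau,\tau b):\tau\in\C^*,\ b\in B'\}$ in $\C\times B$ is irreducible of dimension $\dim B'+1$. Its fiber over $\tau=0$ is conic and contains the origin, so it has pure dimension $\dim B'$. Let $B''$ be a component of this fiber. The same construction, applied to the components of $Y$, gives a closed conic set $Y_0\subset T^*X$ of dimension at most $d+1$. By continuity of the roots, $|b|\subseteq Y_0$ for every $b\in B''$.

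Now apply \eqref{eq:split} to $B''$, obtaining $\hat B''\subseteq\prod B''_i$ with at most $n$ factors. Each $B''_i$ is conic and integral, so all of its members are supported in a single component $Y_i$ of $Y_0$. There are two cases.

If $\dim B''_i\ge2$, then $Y_i$ contains two spectral varieties, neither of which is a multiple of the other. The multiples of either one fill out a set of dimension $d+1$, so $Y_i$ is a cone. By \ref{lemma:web} it is a hyperbolic web.

If $\dim B''_i\le1$, then $B''_i$ is the origin or the closure of an orbit. So the origin is cut out in $B''_i$ by at most one equation.

Impose these equations on $\hat B''$ for all $i$ of the second kind. The solution set is conic and contains the origin, so each of its components has codimension at most $n$. Let $B_0$ be the image of one of them in $B$. Its codimension is at most $10\gamma n+n\le11\gamma n$. All of its members are supported on the zero section and on the hyperbolic webs $Y_i$ of the first kind. By \ref{lemma:nu}, $B_0$ is covered by the images of finitely many maps \eqref{eq:pullback}. These images are closed and $B_0$ is irreducible, so it lies in one of them.
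\end{proof}

\begin{cor}\label{cor:eps}
If only webs of weight at least $\epsilon$ are allowed in \ref{thm:conic}, then the conclusion holds with codimension at most $\frac12\epsilon n^2+13\gamma n$.
\end{cor}

\begin{proof}
Choose a component of the preimage of $B_0$ in $\prod\cA_{r_i}(Y_i)$ which maps onto $B_0$. It is conic. Set to zero all coordinates belonging to webs of weight less than $\epsilon$. By \ref{lemma:numerics}, there are at most $\frac12\epsilon n^2+2\gamma n$ of them, and the solution set contains the origin.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Part (1) is \ref{thm:finite}. A component $\Sigma$ is closed and $\C^*$-invariant by the first assertion of \ref{thm:arapura}. Since $h$ is proper and equivariant, $B=h(\Sigma)$ is a closed conic subvariety of $\cB_n$. Apply \ref{thm:conic} and \ref{cor:eps} to it. Every fiber of $\Sigma\to B$ has dimension at least $\dim\Sigma-\dim B$. So the codimension of $h^{-1}(B_0)\cap\Sigma$ in $\Sigma$ is at most that of $B_0$ in $B$.
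\end{proof}

\begin{proof}[Proof of theorem \ref{thm:dim}]
The largest weight exists by \ref{thm:finite}. The components of $\cB_n$ are conic, so \ref{thm:conic} and \ref{lemma:numerics} give
$$\dim\cB_n\le\sum_i\left(\tfrac12\delta(a_ir_i)^2+2\gamma a_ir_i\right)+11\gamma n\le\tfrac12\delta n^2+13\gamma n .$$
If $\delta>0$, take a web of weight $\delta$ and $r=\lfloor n/a\rfloor$. Then \eqref{eq:pullback} and \ref{lemma:numerics} give $\dim\cB_n\ge\frac12\delta n^2-O(n)$.

For the character variety we use an argument from \cite[\S4]{a}. The homeomorphic spaces $M_B(X,n)$ and $M_{Dol}(X,n)$ have the same dimension $D$. Some fiber of $h$ contains a projective variety $F$ of dimension at least $D-\dim\cB_n$. Its fundamental class is nonzero in the homology of the quasiprojective space $M_{Dol}(X,n)$. But $M_B(X,n)$ is affine, so its homology vanishes above degree $D$ \cite{n}. Hence $2\dim F\le D$, and
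$$D\le2\dim\cB_n\le\delta n^2+26\gamma n .\qedhere$$
\end{proof}

\section{Examples}

We begin with the webs which are single valued.

\begin{ex}
Let $f:X\to C$ be a pencil. It defines a web with $a=1$. Along a component of multiplicity $m$ of a fiber, $df$ vanishes to order $m-1$. Regularity of a symmetric differential on $X$ can be checked in codimension one. It follows that
$$N=K_C+\sum_{c}\left(1-\frac1{m_c}\right)c,$$
where $m_c$ is the smallest multiplicity occurring in $f^{-1}(c)$. This is the canonical class of Campana's orbifold base \cite{c1}.

For $X=C\times\PP^1$, with $C$ of genus $g\ge2$, all symmetric differentials come from $C$. So $\delta=2g-2$, while $\dim M_B(X,n)=(2g-2)n^2+2$. Thus the leading term of the bound for $M_B$ in \ref{thm:dim} can be attained. It is not attained for every $X$. Campana \cite{c2} has constructed simply connected surfaces carrying a pencil with $\deg N>0$.
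\end{ex}

A hyperbolic web need not become a pencil on any \'etale cover.

\begin{ex}
Let $C$ be a curve of genus at least $2$. By Kawamata's construction \cite[4.1.12]{l}, there is a smooth surface $X$, finite over the symmetric square of $C$, on which the diagonal pulls back to $3D$ with $D$ smooth. The two points $z_1,z_2\in C$ define a two-valued map from $X$ to $C$. Near a point of $D$ we can write $(z_1-z_2)^2=u^3$, where $u$ is a local equation of $D$. Then
$$2\,dz_1=d(z_1+z_2)+\tfrac32u^{1/2}du$$
is bounded. So each nonzero holomorphic one-form on $C$ gives a spectral variety of degree two, and all of these lie in one cone. By \ref{lemma:web}, this cone is a hyperbolic web. Its two sheets are exchanged by a small loop around $D$, and this remains true on every \'etale cover of $X$.
\end{ex}

Finally, the error term in \ref{thm:main} has the right order.

\begin{ex}\label{ex:product}
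Let $X=C_1\times C_2$, where both curves have genus $g\ge2$, and let $n=r^2$. Exterior tensor product gives a finite map
$$M_{Dol}(C_1,r)\times M_{Dol}(C_2,r)\to M_{Dol}(X,n).$$
By the K\"unneth formula it is an isomorphism on tangent spaces at pairs of stable points. So its image is a component $\Sigma$ whose general point is stable. The eigenforms of its members are the sums $\lambda_1+\lambda_2$, where $\lambda_i$ is an eigenform on $C_i$.

Suppose that both $\lambda_i$ are nonzero, and let $\Gamma_i$ be the normalizations of their spectral curves. The form $\lambda_1+\lambda_2$ has only finitely many zeros on $\Gamma_1\times\Gamma_2$. Away from them it trivializes the pullback of the line bundle $\cT$ of the cone which it spans. Hence $h^0(\cT^j)\le1$ for all $j$, and this cone is not a hyperbolic web.

So a point of $h(\Sigma)$ can lie in the image of a map \eqref{eq:pullback} only if one of the two Higgs fields is nilpotent. This condition has codimension $(g-1)n+1$.
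\end{ex}

\begin{thebibliography}{MM}

\bibitem[A]{a}
D. Arapura. Geometry of cohomology support loci II: integrability of Hitchin's map. {\em arXiv preprint} (January 1997).

\bibitem[Be]{be}
A. Beauville. Annulation du $H^1$ pour les fibr\'es en droites plats. {\em Lect. Notes in Math.} {\bf 1507}, Springer-Verlag (1992), 1--15.

\bibitem[Bo]{bo}
F. Bogomolov. Holomorphic tensors and vector bundles on projective varieties. {\em Math. USSR Izv.} {\bf 13} (1979), 499--555.

\bibitem[C1]{c1}
F. Campana. Orbifolds, special varieties and classification theory. {\em Ann. Inst. Fourier} {\bf 54} (2004), 499--630.

\bibitem[C2]{c2}
F. Campana. Fibres multiples sur les surfaces: aspects g\'eom\'etriques, hyperboliques et arithm\'etiques. {\em Manuscripta Math.} {\bf 117} (2005), 429--461.

\bibitem[CN]{cn}
T.-H. Chen, B. C. Ng\^o. On the Hitchin morphism for higher-dimensional varieties. {\em Duke Math. J.} {\bf 169} (2020), 1971--2004.

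\bibitem[CS]{cs}
K. Corlette, C. Simpson. On the classification of rank-two representations of quasiprojective fundamental groups. {\em Compos. Math.} {\bf 144} (2008), 1271--1331.

\bibitem[DM]{dm}
R. Donagi, E. Markman. Spectral covers, algebraically completely integrable Hamiltonian systems, and moduli of bundles. {\em Lect. Notes in Math.} {\bf 1620}, Springer-Verlag (1996), 1--119.

\bibitem[GL]{gl}
M. Green, R. Lazarsfeld. Higher obstructions to deforming cohomology groups of line bundles. {\em J. Amer. Math. Soc.} {\bf 4} (1991), 87--103.

\bibitem[L]{l}
R. Lazarsfeld. Positivity in algebraic geometry I. Springer-Verlag (2004).

\bibitem[LP]{lp}
R. Lazarsfeld, M. Popa. Derivative complex, BGG correspondence, and numerical inequalities for compact K\"ahler manifolds. {\em Invent. Math.} {\bf 182} (2010), 605--633.

\bibitem[MP]{mp}
M. Mendes Lopes, R. Pardini. The geography of irregular surfaces. {\em arXiv:0909.5195}.

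\bibitem[N]{n}
R. Narasimhan. On the homology groups of Stein spaces. {\em Invent. Math.} {\bf 2} (1967), 377--385.

\bibitem[R]{r}
I. Rapinchuk. On the character varieties of finitely generated groups. {\em arXiv:1308.2692}.

\bibitem[S]{s}
C. Simpson. Moduli of representations of the fundamental group of a smooth projective variety, I: {\em Publ. Math. I.H.E.S.} {\bf 79} (1994), 47--129; II: {\em Publ. Math. I.H.E.S.} {\bf 80} (1994), 5--79.

\bibitem[T]{t}
Q. A. Tran. Rank two cohomology jump loci on projective varieties. {\em arXiv:2610.36251}.

\bibitem[Z]{z}
K. Zuo. Factorizations of nonrigid Zariski dense representations of $\pi_1$ of projective algebraic manifolds. {\em Invent. Math.} {\bf 118} (1994), 37--46.

\end{thebibliography}
\end{document}
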